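\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Stable Orbifold Singularities of the Ricci Flow\\ in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that orbifold points in the singularity models of four-dimensional Ricci flow cannot always be perturbed away. On certain closed four-manifolds, one of them homeomorphic to $\mathbb{CP}^2\#\mathbb{CP}^2$, we find an open set of metrics whose Ricci flows all develop a finite time singularity modeled on the same singular shrinker. The model is a $\Z_9$-quotient of the Feldman--Ilmanen--Knopf soliton. A Ricci-flat ALE rational homology ball bubbles off at each of its two orbifold points, and the curvature blows up at the rate $(T-t)^{-2+1/\sqrt2}$. No symmetry or K\"ahler condition is imposed on the flows. The main point is that the bubbles have index zero and that their null directions, which the known bounds on the Morse index leave undecided, are all stable.
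\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

This article concerns the stability of orbifold singularities in four-dimensional Ricci flow. Finite time singularities of the flow $\partial_t g=-2\Ric(g)$ are modeled on gradient Ricci shrinkers, that is, on solutions of
\begin{equation}\label{grs}
\Ric(g)+\nabla^2 f=\frac g2 .
\end{equation}
At a Type I singularity the model is smooth \cite{EMT}. In general one has to allow singular models, and Bamler \cite{Bam} proved that in dimension four they are orbifolds with isolated singular points. The same orbifolds arise as limits of smooth shrinkers \cite{HM}, in which case the singular points are formed by the bubbling of Ricci-flat ALE spaces \cite{BY}.

One hopes that a generic flow only sees a short list of stable models, as in mean curvature flow \cite{CM}. For Ricci flow this program goes back to \cite{CHI}, and a precise conjecture is stated in \cite{KO}. An important recent step concerns the blowdown shrinker of Feldman--Ilmanen--Knopf \cite{FIK}, which we call FIK. Naff--Ozuch \cite{NO1} proved that it is linearly stable, and Kim--Ozuch \cite{KO} proved that it forms from an open set of initial metrics. A basic question for the program is whether the list can be restricted to smooth shrinkers. In other words, can orbifold points always be removed by perturbing the initial metric?

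Yudowitz \cite{Yud} studied how linear stability behaves under bubbling. For a bubbling sequence of shrinkers, he bounded the Morse index below by the total index of the limit orbifold and the bubbles, and above by their total index plus nullity. A bubble always has null directions, since it can be rescaled. These bounds therefore leave open whether bubbling is itself a source of instability. Deruelle--Ozuch \cite{DO} showed that the motion of a hyperk\"ahler bubble in its null directions is governed by the curvature at the orbifold point, and used this to construct ancient and immortal flows. For shrinkers the evidence has pointed toward instability. A hyperk\"ahler bubble has a growing direction on every positive Einstein orbifold \cite{DO}, and on every K\"ahler shrinker at a point with group in $SU(2)$ \cite{NO2}. Moreover, finite time singularities of the flow on compact K\"ahler surfaces are of Type I \cite{CHM,CCHZ,XZ}. Bubbling at a finite time is known for Appleton's $U(2)$-invariant flows on $T^*S^2$ \cite{App}, and in higher dimensions for the examples in \cite{LTZ,Sto1}.

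We show that the answer to the question is no. We first describe the model and the bubble.

\begin{definition}\label{models}
Let $\xi=e^{2\pi i/9}$.
\begin{enumerate}
\item $(Z,g_Z,f)$ is the quotient of the FIK shrinker, which lives on the blow-up of $\C^2$ at the origin, by the group $\Z_9$ generated by $(z_1,z_2)\mapsto(\xi z_1,\xi^{-1}z_2)$.
\item $(V,b)$ is the Ricci-flat K\"ahler ALE manifold asymptotic to $\C^2/\Gamma$, where $\Gamma$ is generated by $\mathrm{diag}(\xi,\xi^2)$, which is a free $\Z_3$-quotient of a Gibbons--Hawking space with three centers.
\item $N$ is the compact manifold with boundary obtained from a large sublevel set of $f$ in $Z$ by replacing a neighborhood of each singular point by a large ball in $V$.
\end{enumerate}
\end{definition}

We will see that $Z$ has two singular points, and that each is modeled on $\C^2/\Gamma$ once the orientation is reversed. The manifold $V$ has the rational homology of a point, and $\partial N$ is a lens space. Our main result is the following.

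\begin{theorem}\label{main}
Let $M$ be a closed smooth four-manifold which contains $N$. There is a non-empty set $\mathcal O$ of smooth metrics on $M$, open in the $C^4$-topology, with the following property. The Ricci flow $g(t)$ starting at any metric in $\mathcal O$ has a first singular time $T<\infty$. If $x_t$ is a point where $|\Rm_{g(t)}|$ is maximal, then as $t\nearrow T$:
\begin{enumerate}
\item $(M,(T-t)^{-1}g(t),x_t)$ converges in the pointed orbifold Cheeger--Gromov sense to $(Z,g_Z)$, based at a singular point.
\item A copy of $V$ bubbles off at each of the two singular points. In particular, after rescaling by $|\Rm_{g(t)}|(x_t)$, the manifolds $(M,g(t),x_t)$ subconverge smoothly to a multiple of $(V,b)$.
\item $(T-t)^{2-1/\sqrt2}\max_M|\Rm_{g(t)}|$ converges to a positive constant, and the volume of $(M,g(t))$ stays bounded away from zero.
\end{enumerate}
\end{theorem}

Pointed orbifold Cheeger--Gromov convergence means pointed Gromov--Hausdorff convergence which is smooth away from the singular points. As in \cite{KO}, we call the limit in (1) the tangent flow of the singularity. The hypothesis on $M$ is easy to meet.

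\begin{corollary}\label{cor}
There is a smooth four-manifold $M_0$, homeomorphic to $\mathbb{CP}^2\#\mathbb{CP}^2$, such that Theorem \ref{main} applies to $M_0\#Y$ for every closed smooth four-manifold $Y$. On each of these manifolds, the metrics whose Ricci flow has a singular tangent flow at its first singular time form a set with non-empty interior.
\end{corollary}

Thus any theory of generic Ricci flow in dimension four has to include shrinkers with orbifold points, as well as Ricci-flat ALE bubbles. In particular the shrinkers in the conjecture of \cite{KO} cannot be required to be smooth. The theorem also provides an example for Question 2 of \cite{NO2}, which asks for stable non-compact orbifold shrinkers, with stability understood here as stability among smooth flows.

The reason for stability is as follows. The $\Z_3$-cover of $V$ is hyperk\"ahler, and its null directions are indexed by a self-dual form together with a cohomology class. Those which involve the K\"ahler form of $V$ would grow. However, none of them descends to $V$, because $b_2(V)=0$. The two remaining directions rescale and rotate the bubble. We show that the length scale $\ell$ of the bubble obeys $(\log\ell)'\approx\kappa$, where $\kappa$ is a component of the curvature at the orbifold point. On $Z$ one finds
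\[
\kappa=-\frac{\frac12+\beta}{T-t},\qquad \beta:=\frac{2-\sqrt2}{4}>0 .
\]
So the bubble shrinks faster than the shrinker does. The value of $\kappa$ uses that the bubble is glued in with the orientation opposite to the complex one, which is why this cannot be seen in K\"ahler--Ricci flow.

The proof is an iteration. Each step runs the flow for a fixed fraction of the remaining time. Within a step we compare the smooth flow with an exact orbifold Ricci flow to which two bubbles have been attached. We control the difference by an $L^2$-estimate, after modulating the size and angle of each bubble. At the end of the step we move the part of the difference which lies away from the bubbles into the orbifold metric. Hardy's inequality shows that what remains is smaller than it was at the start. The orbifold metrics then form a Ricci flow with small jumps, and linear stability of FIK makes them converge to $Z$. This scheme does not need any comparison between $\beta$ and the spectral gap of FIK.

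Several ingredients come from earlier work. The boundary integral which computes $\kappa$ is Biquard's obstruction \cite{Biq}. Its use as an evolution law is due to Brendle--Kapouleas \cite{BK} and Deruelle--Ozuch \cite{DO}, who also observed that their constructions pass to K\"ahler quotients. Combining a Gaussian $L^2$-estimate with barriers on a conical end follows Stolarski \cite{Sto2} and Kim--Ozuch \cite{KO}. We use the linear stability theorem of \cite{NO1} as stated in Theorem \ref{NO}, and we prove the non-linear estimates here.

The paper is organized as follows. Section \ref{prelim} collects facts about $Z$, $V$ and the Ricci--DeTurck equation. Section \ref{operators} treats the two stability operators. In Section \ref{bubble} we follow the bubbles along an arbitrary orbifold Ricci flow for one step. In Section \ref{body} we control the orbifold flow and prove Theorem \ref{main} and Corollary \ref{cor}.

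\section{Preliminaries}\label{prelim}

\subsection{Curvature at an Orbifold Point}

We write $R$ for the scalar curvature and $(\Rm*h)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\Rm*g=\Ric$. The curvature operator is the identity on the unit sphere, so its diagonal blocks on $\Lambda^\pm$ are $W^\pm+\frac R{12}$. We identify $2$-forms with skew endomorphisms, and normalize the inner product on $\Lambda^\pm$ so that complex structures have length one. For $\sigma,\mu\in\Lambda^+$ we have
\[
\sigma\mu=-\la\sigma,\mu\ra+\sigma\times\mu .
\]
Elements of $\Lambda^+$ and $\Lambda^-$ commute, and their products span the traceless symmetric tensors. If the traceless Ricci tensor and $W^-$ vanish, then
\begin{equation}\label{Raction}
\Rm*(\sigma B)=\big((W^+-\tfrac R{12})\sigma\big)B\qquad(\sigma\in\Lambda^+,\ B\in\Lambda^-).
\end{equation}

Let $J\in\Lambda^+$ be the standard complex structure of $\C^2=\R^4$. The group $\Gamma$ fixes $J$. It multiplies $dz_1\wedge dz_2$ by powers of $\xi^3$, so it acts on the plane $J^\perp\subset\Lambda^+$ by the rotations of order three.

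\begin{definition}\label{kappa}
An orbifold point $p$ is \emph{of type $\Gamma$} if some orthonormal frame at $p$ identifies the local group with $\Gamma$. In the orientation of such a frame, $W^+(p)$ commutes with $\Gamma$, so it acts on $J^\perp$ as a scalar $W_\perp$. We set
\[
\kappa_p:=W_\perp-\frac{R(p)}6 .
\]
\end{definition}

The orientation does not depend on the frame, since the oriented lens spaces $L(9,2)$ and $L(9,-2)$ are different.

\subsection{The Orbifold Shrinker}\label{shrinker}

The FIK shrinker is K\"ahler and $U(2)$-invariant. It is asymptotically conical, so $|\nabla^i\Rm|\le C_i(1+f)^{-1-i/2}$. We normalize $f$ by $R+|\nabla f|^2=f$. The exceptional sphere $E$ is totally geodesic and round, and $f$ is constant on it. See \cite{FIK} for these facts.

\begin{lemma}\label{Zlemma}
The orbifold $Z$ has exactly two singular points. Both are of type $\Gamma$, and at both $\kappa_p=-\frac12-\beta$.
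\end{lemma}

\begin{proof}
The action of $\Z_9$ is free away from $E$. On $E=\mathbb{CP}^1$ the generator is a rotation of order nine, so only the two poles have isotropy. They are exchanged by the isometry $(z_1,z_2)\mapsto(z_2,z_1)$. In the chart $(z_1,z_2/z_1)$ at one pole, the generator is $\mathrm{diag}(\xi,\xi^{-2})$. Conjugating the second coordinate turns it into $\mathrm{diag}(\xi,\xi^2)$. So the pole is of type $\Gamma$ for the reversed orientation. Choose an orthonormal frame adapted to the complex structure of FIK, with $e_1,e_2$ tangent to $E$. Then $J$ corresponds to $\pm(e_{12}-e_{34})$.

By \eqref{grs}, $\Ric=\frac12g$ on $TE$. Since $c_1\cdot E=1$, the sphere $E$ has area $4\pi$, and so the sectional curvature $K_{12}$ equals $1$. The bisectional curvature $B=K_{13}+K_{14}=R_{1234}$ is therefore $\Ric(e_1,e_1)-K_{12}=-\frac12$. We also have $R=2(K_{12}+K_{34}+2B)$. The value of the curvature operator on the unit form in the direction $e_{12}-e_{34}$ is
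\[
\tfrac12(K_{12}+K_{34})-B=\tfrac R4-2B .
\]
The corresponding diagonal block has trace $\frac R4$, so it equals $B$ on $J^\perp$. Thus $W_\perp=-\frac12-\frac R{12}$ and $\kappa_p=-\frac12-\frac R4$.

It remains to find $R$ on $E$. Write the K\"ahler form as $2i\partial\bar\partial P$, with $P$ a function of $\log|z|^2$. Put $u=P'\in(1,\infty)$ and $P''=y(u)$. With $f=cu+\mathrm{const}$, equation \eqref{grs} becomes
\[
y'+\frac yu-cy=2-u,\qquad y(1)=0 .
\]
The solution without exponential growth is $y=\frac uc+\frac{2(1-c)}{c^2}+\frac{2(1-c)}{c^3u}$, and $y(1)=0$ gives $c=\sqrt2$. On $E$ we get $\Delta f=c(y'+y/u)=\sqrt2$. Hence $R=2-\sqrt2=4\beta$.
\end{proof}

Let $\Psi_\tau$ be the flow of $-\nabla f/\tau$, with $\Psi_1=\mathrm{id}$. Set
\[
\bar g_\tau=\tau\Psi_\tau^*g_Z,\qquad F_\tau=\tau\Psi_\tau^*f .
\]
Then $\partial_\tau\bar g_\tau=2\Ric(\bar g_\tau)$, so this is the shrinking flow with $\tau$ the time left until the singularity. The soliton identities and the curvature decay give
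\begin{equation}\label{Fbounds}
|\partial_\tau F_\tau|+|\nabla^2F_\tau|\le C,\qquad|\nabla F_\tau|^2\le CF_\tau,\qquad|\Rm|+|\partial_\tau\bar g_\tau|\le C/F_\tau .
\end{equation}
Away from the image of $E$, both $\bar g_\tau$ and $F_\tau$ extend smoothly to $\tau=0$. The limit $F_0$ is proper and vanishes exactly on the image of $E$.

\subsection{The Bubble}

Let $\widetilde V$ be the Gibbons--Hawking space whose three centers form an equilateral triangle. It is a hyperk\"ahler ALE manifold with $b_2=2$ and Euler characteristic $3$. The rotation of the triangle lifts to a free isometric action of $\Z_3$, and the quotient $(V,b)$ is a Ricci-flat K\"ahler ALE manifold with group $\Gamma$ at infinity \cite{Suv,Wri}. It has Euler characteristic $1$, so $b_2(V)=0$.

After rescaling $b$, we fix a chart $x$ which identifies the end of $V$ with $\{r\ge\frac12\}\subset\R^4/\Gamma$, where $r=|x|$. If $e$ is the flat metric, we may assume \cite{BKN,Kro} that
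\[
|\nabla^i(b-e)|\le C_ir^{-4-i}.
\]
We extend $r$ to a positive function on $V$ which is less than $\frac12$ off the end. The parallel self-dual forms of $\widetilde V$ are asymptotic to the constant ones, and we identify both with $\Lambda^+$.

For $w=(w_1,w_2)\in\R^2$, choose diffeomorphisms $\Phi_w$ of $V$ which depend smoothly on $w$, with $\Phi_0=\mathrm{id}$ and $\Phi_w(x)=e^{-w_1+w_2J}x$ for large $r$, locally uniformly in $w$. Set
\[
b_w=e^{2w_1}\Phi_w^*b .
\]
This is the bubble rescaled by $e^{w_1}$ and rotated by the angle $w_2$. For bounded $w$, the tensor $b_w-e$ and its $w$-derivatives satisfy the same decay estimates as $b-e$.

\subsection{The Ricci--DeTurck Equation}

For metrics $\hat g$ and $g=\hat g+h$, let $D(g,\hat g)$ be DeTurck's vector field, the $g$-trace of the difference of the two connections. Shi's formula \cite{Shi} gives
\begin{align}
-2\Ric(g)+\Lie_{D(g,\hat g)}g&=-2\Ric(\hat g)+\Delta_Lh+\mathcal N(h),\label{deturck}\\
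\mathcal N(h)&=(g^{ab}-\hat g^{ab})\nabla_a\nabla_bh+O\big(|\nabla h|^2+|\Rm||h|^2\big),\nonumber
\end{align}
for $|h|\le\frac12$. All terms on the right refer to $\hat g$, and $\Delta_Lh=\Delta h+2\Rm*h-\Ric\circ h-h\circ\Ric$. We will use the following standard estimate at several scales.

\begin{lemma}\label{interior}
Let $\hat g(t)$, $0\le t\le t_1\le1$, be metrics of bounded geometry on a ball $B_2$ of radius two, or on a finite quotient of one. Suppose that $|h|$ is less than a universal constant and that
\[
\partial_th=\Delta_Lh+\mathcal N(h)+\Lie_Uh+S,
\]
where $\partial_t\hat g$, $U$ and $S$ have bounded spatial derivatives. Then on $B_1$, for $t\ge\frac1{10}$,
\[
|\nabla^ih|\le C_i\Big(\sup_t\|h\|_{L^2(B_2)}+\sup_t\|S\|_{C^{i+1}(B_2)}\Big).
\]
If $\|h(0)\|_{C^{i+2}(B_2)}\le1$, the estimate holds for all $t$ after this norm is added to the right side. The constant $C_i$ depends on the injectivity radius and on bounds for $i+4$ derivatives of the curvature and the other data.
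\end{lemma}

Indeed, the Bernstein argument of Shi and Simon \cite{Shi,Sim} bounds $\nabla h$. The equation is then a linear system with bounded coefficients and scalar principal part close to $\Delta$. Parabolic $L^p$-estimates apply to it and to its spatial derivatives. No regularity of $S$ in time is needed.

\section{Properties of the Stability Operators}\label{operators}

\subsection{The Drift Einstein Operator on the Shrinker}

Let $L_fu=\Delta u-\nabla_{\nabla f}u+2\Rm*u$, and write $\|\cdot\|_f$ for the norm of $L^2(e^{-f}dV)$. Since the curvature is bounded, $L_f$ is self-adjoint with discrete spectrum tending to $-\infty$; see \cite[Section 3.1]{Yud}. We use the strict linear stability of FIK in the following form.

\begin{theorem}[Naff--Ozuch \cite{NO1}; see also \cite{KO}]\label{NO}
On the FIK shrinker, the solutions of $L_fu=\mu u$ with $\mu\ge0$ span a nine-dimensional space, generated by $\Ric$ and by infinitesimal diffeomorphisms. In particular, this space contains no non-zero tensor which is orthogonal to $\Ric$ and satisfies $\mathrm{div}(e^{-f}u)=0$.
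\end{theorem}

Let $\mathcal U$ be the $\Z_9$-invariant part of this space, viewed on $Z$, and let $\Pi$ be the orthogonal projection onto $\mathcal U$. There is a $\lambda>0$ such that $L_f\le-\lambda$ on $\mathcal U^\perp$.

\begin{corollary}\label{gauge}
There is a finite-dimensional space of pairs $(c,Y)$, with $c\in\R$ and $Y$ a compactly supported vector field on $Z$, on which the map $(c,Y)\mapsto\Pi(\Lie_Yg_Z-2c\,\Ric)$ is an isomorphism onto $\mathcal U$.
\end{corollary}

\begin{proof}
Suppose that $u\in\mathcal U$ is orthogonal to all tensors $\Lie_Yg_Z-2c\,\Ric$. Then $u\perp\Ric$ and $\mathrm{div}(e^{-f}u)=0$, so $u=0$. Hence the map is onto when all pairs are allowed, and we restrict it to a complement of its kernel.
\end{proof}

\subsection{The Einstein Operator on the Bubble}

Let $\dot H^1$ be the completion of the compactly supported symmetric $2$-tensors on $V$ in the norm $\|\nabla h\|_{L^2}$. Hardy's inequality $\|h/r\|_{L^2}\le C\|\nabla h\|_{L^2}$ holds on $V$. Set
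\[
Q_b(h)=\int_V|\nabla h|^2-2\la\Rm*h,h\ra .
\]
For $\mu\in\Lambda^+$ and $x\in\R^4\setminus\{0\}$, let $B_\mu(x)$ be the unique element of $\Lambda^-$ with $B_\mu(x)x=-\mu x$. Fix an orthonormal basis $\sigma_1,\sigma_2$ of $J^\perp$.

\begin{lemma}\label{kernel}
The form $Q_b$ is non-negative on $\dot H^1$, and its null space $\mathcal K$ has dimension two. Every $\phi\in\mathcal K$ is traceless and divergence-free, solves $\Delta_L\phi=0$, and has an expansion
\begin{equation}\label{tail}
\phi=r^{-4}\sum_{a=1}^2\sigma_aB_{\mu_a}(x)+O(r^{-9/2}),\qquad\mu_1,\mu_2\in J^\perp,
\end{equation}
which may be differentiated. If $\phi_1,\phi_2$ is a basis of $\mathcal K$, then
\begin{equation}\label{coerV}
Q_b(h)\ge c\|\nabla h\|_{L^2}^2-C\sum_j\la h,\phi_j\ra_{L^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Lift to $\widetilde V$. A symmetric tensor can be written as $ub+\sum_{a=0}^2\sigma_a\gamma_a$, where $\sigma_0=J$ and the $\gamma_a$ are anti-self-dual forms. The $\sigma_a$ are parallel, and $-\Delta_L$ acts on $u$ and on each $\gamma_a$ as the Hodge Laplacian. So $Q_b$ is a positive combination of $\|du\|^2$ and the $\|d\gamma_a\|^2$. It vanishes exactly when $u=0$ and each $\gamma_a$ is closed. Such a tensor is traceless and divergence-free.

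A closed anti-self-dual form $\gamma\in\dot H^1$ has an expansion at infinity. Its leading term is a homogeneous closed anti-self-dual form on $\R^4\setminus\{0\}$ of degree at most $-2$. By separation of variables there is no such form of degree $-2$ or $-3$, and those of degree $-4$ are the forms $r^{-4}B_\mu$; compare \cite{Biq}. So $\gamma=r^{-4}B_{\mu(\gamma)}+O(r^{-9/2})$. In particular $\gamma$ belongs to the space $\mathcal H$ of $L^2$ harmonic $2$-forms, which is isomorphic to $H^2(\widetilde V;\R)=\R^2$ \cite{HHM}.

Since $b_2(V)=0$, the group $\Z_3$ acts on $\mathcal H$ by non-trivial rotations. The space $\mathcal K$ consists of the invariant elements of
\[
\Lambda^+\otimes\mathcal H=(\R J\otimes\mathcal H)\oplus(J^\perp\otimes\mathcal H).
\]
The first summand has none, and the second has a two-dimensional space of them. The map $\gamma\mapsto\mu(\gamma)$ is equivariant, so it takes values in $J^\perp$. This proves \eqref{tail}.

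Since $|\Rm|=O(r^{-6})$, the form $Q_b$ is a compact perturbation of the squared norm of $\dot H^1$. The functionals $\la\cdot,\phi_j\ra_{L^2}$ are continuous on $\dot H^1$, because $r\phi_j\in L^2$, and they separate the points of $\mathcal K$. This gives \eqref{coerV}.
\end{proof}

Let $v=2\pi^2/9$ be the volume of $S^3/\Gamma$. For $\phi$ as in \eqref{tail}, define
\[
c_1(\phi)=\sum_a\la\sigma_a,\mu_a\ra,\qquad c_2(\phi)=\sum_a\la\sigma_a\times\mu_a,J\ra .
\]
We have $\sigma B_\mu(x)x=\la\sigma,\mu\ra x-(\sigma\times\mu)x$. Let $\nu$ be the outward normal of a sphere $\{r=s\}$, and let $A$ be a symmetric matrix commuting with $\Gamma$. Then
\begin{equation}\label{flux}
\lim_{s\to\infty}\int_{r=s}\phi(Ax,\nu)=\frac v4\,c_1(\phi)\operatorname{tr}A,\qquad\lim_{s\to\infty}\int_{r=s}\phi(Jx,\nu)=-v\,c_2(\phi).
\end{equation}

\begin{lemma}\label{gram}
For $\phi\in\mathcal K$ and $i=1,2$ we have $\la\partial_{w_i}b_w|_{w=0},\phi\ra_{L^2}=-2v\,c_i(\phi)$. The map $(c_1,c_2):\mathcal K\to\R^2$ is an isomorphism.
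\end{lemma}

\begin{proof}
The two derivatives are $2b+\Lie_{Y_1}b$ and $\Lie_{Y_2}b$, where $Y_1=-x$ and $Y_2=Jx$ for large $r$. Since $\phi$ is traceless and divergence-free, the formula follows from \eqref{flux} by integration by parts.

Replacing each $\sigma_a$ by $J\times\sigma_a$ preserves $\mathcal K$ and sends $(c_1,c_2)$ to $(c_2,-c_1)$. So it suffices to show that $c_1\not\equiv0$. Following \cite{BH}, solve $\Delta u=4$ with $u=\frac12r^2+O(r^{-1})$, and set $\phi=b-\nabla^2u$. This tensor decays and satisfies $\Delta_L\phi=0$, so it lies in $\mathcal K$. It is non-zero, because a complete manifold with $\nabla^2u=b$ is flat. Finally $\|\phi\|^2=-\la\nabla^2u,\phi\ra=-v\,c_1(\phi)$.
\end{proof}

\section{Bubble Region Analysis}\label{bubble}

\subsection{Desingularizations}

In this section $X$ is a closed orbifold with exactly two singular points $p_1,p_2$, both of type $\Gamma$. We consider metrics $G$ on $X$ such that
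\begin{equation}\label{bdd}
|\nabla^i\Rm|\le C_0\ \ (i\le10),\qquad\mathrm{Vol}\,B(x,1)\ge C_0^{-1}\ \ (x\in X),\qquad d(p_1,p_2)\ge C_0^{-1}.
\end{equation}
Constants may depend on $C_0$, but not otherwise on $X$ or $G$. Fix a small radius $r_0=r_0(C_0)$. Also fix a smooth function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

At each singular point $p$, choose a frame as in Definition \ref{kappa}. In the associated normal coordinates, $G=e+H$ with $H=O(r^2)$. Let $\eps$ be small, and let $w=w^p\in\R^2$ be bounded. Let $b^\eps_w$ be the metric $\eps^2b_w$, written in the chart of $V$ scaled by $\eps$. Replace $\{r<\eps\}\subset X$ by the corresponding part of $V$. On the resulting manifold define
\begin{equation}\label{glue}
\hat g=\begin{cases}
b_w^\eps+\chi(r/\eps)H,&r\le r_0,\\
G+(1-\chi(r/r_0))(b_w^\eps-e),&r\ge2\eps .
\end{cases}
\end{equation}
The two formulas agree on the overlap, and $\hat g=G$ away from the two balls $\{r\le2r_0\}$. We call $\hat g$ a \emph{gluing} of $G$ with \emph{sizes} $\ell_p=\eps e^{w_1^p}$. Unlabeled norms and inner products are those of $L^2(\hat g)$.

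Call a tensor $h$ \emph{negligible} if $\|h\|\le C\eps^4$ and $\eps^i|\nabla^ih|\le C\eps^2$ for $i\le4$. Changing $r_0$ by a bounded factor changes $\hat g$ by a negligible tensor. Up to isometry, the same is true if we absorb $w_2^p$ into the frame, or change $\eps$ by a bounded factor while keeping the sizes. Indeed, the two gluings then agree for $r\ge C\eps$, and for $r\le C\eps$ each differs from the bubble metric by $O(\eps^2)$.

\begin{definition}\label{desing}
A smooth metric $g$ is an \emph{$\alpha$-desingularization} of $G$ with sizes $\ell_1,\ell_2$ if it is isometric to $\hat g+h$, where $\hat g$ is a gluing of $G$ with $\eps=\ell_1$ and $w^p=(\log(\ell_p/\ell_1),0)$, and
\[
\|h\|<\alpha\eps^3,\qquad\eps^i|\nabla^ih|<\alpha\eps^{1/2}\quad(0\le i\le4).
\]
\end{definition}

The goal of this section is the following result.

\begin{proposition}\label{step}
Given $C_0$ and $\alpha>0$, there is an $\eps_0>0$ with the following property. Let $G(t)$, $t\in[0,\frac12]$, be a Ricci flow on $X$ satisfying \eqref{bdd}. Let $g_0$ be a $1$-desingularization of $G(0)$ with sizes $\ell_1=\eps\le\eps_0$ and $\ell_2\in[e^{-2}\eps,e^2\eps]$. Then the Ricci flow $g(t)$ starting at $g_0$ exists on $[0,\frac12]$, and there are sizes $\ell_p(t)$ such that:
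\begin{enumerate}
\item $\big|\log(\ell_p(t)/\ell_p)-\int_0^t\kappa_p(G(t'))\,dt'\big|\le C\eps^{1/4}$.
\item For $t\in[\frac15,\frac12]$, $g(t)$ is isometric to $\hat g+h$, where $\hat g$ is a gluing of $G(t)$ with sizes $\ell_p(t)$. For all $i$ we have $\eps^i|\nabla^ih|\le C_i\eps^{3/5}$ everywhere. For each fixed $d>0$ and small $\eps$, we have $|\nabla^ih|\le C_{i,d}\,\eps^{13/5}$ at distance at least $d$ from the singular points.
\item There are a time $t_*\in[\frac14,\frac13]$ and a symmetric tensor $j$ on $X$, with $|\nabla^ij|_{G(t_*)}\le\eps^2$ for $i\le22$, such that $g(t_*)$ is an $\alpha$-desingularization of $G(t_*)+j$ with sizes $\ell_p(t_*)$.
\end{enumerate}
\end{proposition}

\subsection{The Approximate Solution}

Evolve the frame at each singular point by $\partial_te_a=\Ric(e_a)$. It stays orthonormal and continues to identify the local group with $\Gamma$. The associated normal coordinates move with a velocity field which vanishes at $p$. Cut this field off, and pull $G(t)$ back by the resulting flow. If $r_0$ is small, the pulled-back metrics, still called $G(t)$, have the same normal coordinates on $\{r\le2r_0\}$ for all $t$. They satisfy
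\begin{equation}\label{normal}
\partial_tG=-2\Ric(G)+\Lie_UG,\qquad U=\Ric_p(x)+O(r^2),\qquad\partial_tH=O(r^2).
\end{equation}
The derivatives of $U$ are controlled by those of the curvature. For $t\ge\frac1{10}$, derivatives of all orders are bounded by Shi's estimates.

We now keep $\eps$ fixed and regard \eqref{glue} as a family $\hat g(t,w)$ on one manifold, with $w=(w^{p_1},w^{p_2})$ in a bounded set. Let $\widehat U=\chi(r/\eps)U$. Define
\[
\mathcal E=-2\Ric(\hat g)+\Lie_{\widehat U}\hat g-\partial_t\hat g,\qquad\Theta_i=\partial_{w_i}\hat g,
\]
where $\partial_t$ is taken with $w$ fixed. We usually omit the index $p$. For $\phi\in\mathcal K$, let $\tilde\phi$ be the tensor $\eps^2e^{2w_1}\Phi_w^*\phi$, placed on the bubble at $p$ and multiplied by $1-\chi(r/r_0)$.

Set $\rho=\eps+r$ on the balls $\{r\le2r_0\}$, and extend it by a constant. Define the weight
\[
\omega=(\eps/\rho)^4\ \text{ on these balls},\qquad\omega=0\ \text{ elsewhere}.
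\]
Write $\|h\|_1^2=\|\nabla h\|^2+\|h\|^2$. Hardy's inequality on $V$ and a cut-off give $\|h/\rho\|\le C\|h\|_1$. A direct integration gives $\|\rho\omega\|\le C\eps^3$. Therefore
\begin{equation}\label{weights}
\int\omega\le C\eps^4|\log\eps|,\qquad\int\omega|h|\le C\eps^3\|h\|_1,\qquad\int\omega|h|^2\le C\eps^2\|h\|_1^2 .
\end{equation}

\begin{lemma}\label{errors}
We have $|\Rm(\hat g)|\le C(1+\rho^{-2}\omega)$ and $|\Ric(\hat g)|\le C$. Moreover,
\[
|\mathcal E|+|\Theta_i|+|\tilde\phi|+|\partial_w\tilde\phi|+|\Delta_L\tilde\phi|\le C\omega,
\]
and each spatial derivative of these tensors costs a factor $\rho^{-1}$.
\end{lemma}

\begin{proof}
For $r\le r_0$ we have $\hat g-b^\eps_w=O(\rho^2)$, with the corresponding bounds on derivatives. This gives the bounds on the curvature and on $\Delta_L\tilde\phi$, and also $\mathcal E=O(1)$ for $r\le2\eps$. For $2\eps\le r\le r_0$, put $K=b_w^\eps-e=O(\omega)$. By \eqref{normal} and $\Ric(e+K)=0$,
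\[
\mathcal E=-2\big(\Ric(e+H+K)-\Ric(e+H)-\Ric(e+K)\big)+\Lie_UK .
\]
The bracket is $O(|H||\nabla^2K|+|\nabla H||\nabla K|+|\nabla^2H||K|)=O(\omega)$, and $\Lie_UK=O(\omega)$. For $r\ge r_0$ we have $\hat g-G=O(\eps^4)$. The other bounds follow from the definitions.
\end{proof}

The next lemma determines the motion of the bubble.

\begin{lemma}\label{projection}
At each singular point, the matrix $\eps^{-4}\la\Theta_i,\tilde\phi_j\ra$ is bounded and has bounded inverse. For $\phi\in\mathcal K$,
\[
\la\mathcal E,\tilde\phi\ra=\kappa_p\la\Theta_1,\tilde\phi\ra+O(\eps^{17/4}).
\]
\end{lemma}

\begin{proof}
By rescaling the bubble and rotating the coordinates we may assume $w=0$. Compactly supported Lie derivative terms do not matter here, since $\phi$ is divergence-free. We write $b$ and $\phi$ for the metric and the tensor at scale $\eps$. Replacing $\hat g$ by $b$ in the inner products, and removing the cut-off at radius $r_0$, costs $O(\eps^6)$. So Lemma \ref{gram} gives
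\[
\la\Theta_i,\tilde\phi\ra=-2v\eps^4c_i(\phi)+O(\eps^6),
\]
which proves the first claim.

Let $s=\eps^{1/2}$. The region $r\ge s$ contributes at most $C\int_{r\ge s}\omega^2\le C\eps^6$ to $\la\mathcal E,\tilde\phi\ra$. On $r\le s$, put $K=\chi(r/\eps)H$ and $Y=\operatorname{div}K-\frac12\nabla\operatorname{tr}K$. Linearizing the Ricci tensor at $b$ gives
\[
\mathcal E=\Delta_LK+\Lie_{\widehat U-Y}b+O(\rho^2).
\]
The last term contributes $O(\eps^4s^2)$. Since $\Delta_L\phi=0$ and $\operatorname{div}\phi=0$, the other terms contribute
\begin{equation}\label{boundary}
\int_{r=s}\la\phi,\nabla_\nu H\ra-\la\nabla_\nu\phi,H\ra+2\phi(U-Y,\nu).
\end{equation}
In \eqref{boundary} we replace every tensor by its leading term. The error is $O\big(\eps^4(s+(\eps/s)^{1/2})\big)=O(\eps^{17/4})$. The leading term of $H$ is $H_2=-\frac13R_{ikjl}x^kx^l$. For this term $Y=\frac23\Ric_p(x)$, so $U-Y=\frac13\Ric_p(x)$. By \eqref{flux}, the third term of \eqref{boundary} equals
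\[
\tfrac16\,v\eps^4R(p)\,c_1(\phi).
\]

The leading terms of $\phi$ and $H$ are homogeneous of degrees $-4$ and $2$. So the first two terms of \eqref{boundary} have integrand
\[
6r^{-1}\la\phi,H_2\ra=-2r^{-1}(\Rm_p*\phi)(x,x).
\]
Consider the mean over the unit sphere of $(\Rm_p*(\sigma B_\mu(x)))(x,x)$. It is $SO(4)$-invariant and trilinear in $(\Rm_p,\sigma,\mu)$. By Schur's lemma, $W^-$ and the traceless Ricci tensor do not contribute to it. By \eqref{Raction} it therefore equals $\la(W^+-\frac R{12})\sigma,\mu\ra$. Since $\sigma_1,\sigma_2\in J^\perp$, the first two terms of \eqref{boundary} equal
\[
-2v\eps^4\big(W_\perp-\tfrac{R(p)}{12}\big)c_1(\phi).
\]
The sum of all three terms is $-2v\eps^4\kappa_p\,c_1(\phi)$, as claimed.
\end{proof}

\begin{lemma}\label{coercive}
If $h$ is orthogonal to the four tensors $\tilde\phi_j$, two at each singular point, then
\[
-\la\Delta_Lh,h\ra\ge c\|h\|_1^2-C\|h\|^2 .
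\]
\end{lemma}

\begin{proof}
Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ equal to $1$ on $\{r\le r_1\}$ and supported in $\{r\le2r_1\}$. Here $r_1$ is small and fixed. Up to an error $O(\|h\|^2)$, the quadratic form of $h$ is the sum of those of $\chi_1h$ and $\chi_2h$. The curvature is bounded on the support of $\chi_2$, which takes care of $\chi_2h$.

The quadratic form of $\chi_1h$ differs from the one defined by $b_w^\eps$ by at most $Cr_1^2\|\nabla(\chi_1h)\|^2+C\|h\|^2$. At scale $\eps$, the last term of \eqref{coerV} is $C\eps^{-6}\sum_j\la\chi_1h,\phi_j\ra^2$. By orthogonality,
\[
|\la\chi_1h,\phi_j\ra_{L^2(b_w^\eps)}|\le C\int\rho^2\omega|h|\le C\eps^4|\log\eps|^{1/2}\|h\| .
\]
So this term is at most $\|h\|^2$ for small $\eps$. The lemma follows once $r_1$ is small.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

\emph{Step 1: the modulated equation.} We write $g=\hat g(t,w)+h$ and determine $w$ by the four conditions
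\begin{equation}\label{orth}
\la h,\tilde\phi_j\ra=0 .
\end{equation}
For fixed $g$, the derivative of the left side in $w$ is $-\la\Theta_i,\tilde\phi_j\ra+O(\int\omega|h|)$. If $|h|\le\eps^{1/3}$, this is $\eps^4$ times a matrix with bounded inverse, by \eqref{weights} and Lemma \ref{projection}. So \eqref{orth} locally defines $w$ as a smooth function of $t$ and of $g\in C^0$.

For $g_0$ the left side of \eqref{orth} is $O(\eps^5)$. Hence \eqref{orth} can be arranged at $t=0$ by changing $w$ by $O(\eps)$. After this change,
\[
\|h(0)\|\le C\eps^3,\qquad\eps^i|\nabla^ih(0)|\le C\eps^{1/2}\quad(i\le4).
\]

With this choice of $w$, we solve
\[
\partial_tg=-2\Ric(g)+\Lie_{D(g,\hat g)+\widehat U}\,g,\qquad g(0)=g_0 .
\]
This is a strictly parabolic system whose lower order coefficients depend on the smooth functional $w(t,g)$. The usual contraction argument gives a short time solution, which continues as long as $h$ stays small and $w$ stays bounded. Up to diffeomorphisms, it is the Ricci flow of $g_0$. By \eqref{deturck},
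\begin{equation}\label{heq}
\partial_th=\Delta_Lh+\Lie_{\widehat U}h+\mathcal E-\sum w_i'\Theta_i+\mathcal N(h).
\end{equation}
Let $C_1=1+\sum_p\int_0^{1/2}|\kappa_p|\,dt$. We work on the maximal interval on which
\begin{equation}\label{boot}
|h|+\eps|\nabla h|\le\eps^{1/3},\qquad|w(t)-w(0)|\le C_1 .
\end{equation}

\emph{Step 2: the motion of the bubbles.} Set
\[
I=\int\omega\big(|\nabla h|^2+\rho^{-2}|h|^2\big).
\]
By Hardy's inequality, \eqref{boot} and \eqref{weights},
\begin{equation}\label{Ibound}
I\le C\|h\|_1^2,\qquad I\le C\eps^{8/3}|\log\eps|\le\eps^{13/5}.
\end{equation}
Differentiate \eqref{orth} in $t$ and insert \eqref{heq}. Integrating the second order term by parts gives $|\la\mathcal N(h),\tilde\phi_j\ra|\le CI$. The terms which are linear in $h$ come from $\Delta_L$, from $\Lie_{\widehat U}$, and from the time derivatives of $\tilde\phi_j$ and $\hat g$. We move all derivatives onto $\tilde\phi_j$, and use Lemma \ref{errors} and $|\widehat U|\le C\rho$. These terms are then bounded by
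\[
C(1+|w'|)\int\omega|h|\le(1+|w'|)\eps^{17/4}.
\]
Lemma \ref{projection} now gives, at each singular point,
\begin{equation}\label{modul}
|w_1'-\kappa_p|+|w_2'|\le C\eps^{1/4}+C\eps^{-4}I .
\end{equation}
The second bound in \eqref{Ibound}, and the geometric mean of the two bounds, give
\begin{equation}\label{wprime}
|w'|\le C\eps^{-7/5},\qquad|w'|\le C+C\eps^{-27/10}\|h\|_1 .
\end{equation}

\emph{Step 3: the energy estimate.} Pair \eqref{heq} with $h$. Integration by parts gives
\[
|\la\Lie_{\widehat U}h,h\ra|\le C\|h\|^2,\qquad|\la\mathcal N(h),h\ra|\le C\eps^{1/3}\|h\|_1^2 .
\]
By \eqref{weights} and \eqref{wprime},
\[
\Big|\Big\la\mathcal E-\sum w_i'\Theta_i,h\Big\ra\Big|\le C(1+|w'|)\eps^3\|h\|_1\le C\eps^3\|h\|_1+C\eps^{3/10}\|h\|_1^2 .
\]
The time derivative of $\hat g$ is $O(1+|w'|\omega)$. Its effect on $\frac d{dt}\|h\|^2$ is at most $C\|h\|^2+C\eps^{3/5}\|h\|_1^2$. Together with Lemma \ref{coercive}, these bounds give
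\[
\frac d{dt}\|h\|^2\le-c\|h\|_1^2+C\|h\|^2+C\eps^6 .
\]
Therefore
\begin{equation}\label{energy}
\sup_t\|h\|^2+\int\|h\|_1^2\,dt\le C\eps^6 .
\end{equation}
In particular $\int\eps^{-4}I\,dt\le C\eps^2$. Integrating \eqref{modul} proves (1) for $\ell_p(t)=\eps e^{w_1^p(t)}$. It also shows that the second inequality in \eqref{boot} is strict.

\emph{Step 4: pointwise estimates.} Apply Lemma \ref{interior} to \eqref{heq} after parabolic rescaling by $\eps$. At this scale $\hat g$ has bounded geometry. By \eqref{wprime}, the rescaled source and the rescaled time derivative of $\hat g$ are $O(\eps^{3/5})$. By \eqref{energy}, the rescaled $L^2$-norm of $h$ is $O(\eps)$. Including the initial data, we get $|h|+\eps|\nabla h|\le C\eps^{1/2}$ at all times. So the first inequality in \eqref{boot} is strict as well, and the solution exists on $[0,\frac12]$.

For $t\ge\frac15$ the initial data do not enter, and we get $\eps^i|\nabla^ih|\le C_i\eps^{3/5}$. Next apply Lemma \ref{interior} at a scale comparable to $d$, in the region $r\ge d/2$. There the source is $O_d(\eps^4(1+|w'|))=O_d(\eps^{13/5})$. This proves (2).

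\emph{Step 5: changing the orbifold metric.} By \eqref{energy}, there is a $t_*\in[\frac14,\frac13]$ with $\|h(t_*)\|_1\le C\eps^3$. At this time put
\[
j=\chi(r/d)h,\qquad h^{\mathrm{in}}=h-j,
\]
where $j=h$ away from the two balls. Since $h^{\mathrm{in}}$ is supported in $\{r\le2d\}$, Hardy's inequality gives
\[
\|h^{\mathrm{in}}\|\le3d\,\|h/\rho\|\le Cd\,\eps^3,
\]
with $C$ independent of $d$. We fix $d$ so that $Cd$ is much smaller than $\alpha$, and then take $\eps$ small.

By (2) we have $\eps^i|\nabla^ih^{\mathrm{in}}|\le C\eps^{3/5}$ for $i\le4$. Also by (2), $j$ is a smooth tensor on $X$ with $|\nabla^ij|\le\eps^2$ for $i\le22$. The metrics $G(t_*)$ and $G(t_*)+j$ agree on $\{r\le d\}$. On $\{r\ge d\}$, a gluing of either one differs from it by $O_d(\eps^4)$. Hence $\hat g+j$ differs from a gluing of $G(t_*)+j$ by a negligible tensor. As $g(t_*)=\hat g+j+h^{\mathrm{in}}$, this proves (3). All three conclusions are invariant under diffeomorphisms of $X$, so they also hold for the original Ricci flow $G(t)$. \qed

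\section{Body Region Analysis and Proof of the Main Results}\label{body}

\subsection{Admissible Metrics}

Let $M\supset N$ be as in Theorem \ref{main}. Let $X$ be the closed orbifold obtained by replacing $N$ with $\{F_0\le3\}\subset Z$. Gluing two copies of $V$ into $X$ gives back $M$.

For small $\tau>0$, choose metrics $\gamma_\tau$ on $X$ which equal $\bar g_\tau$ on $\{F_0\le2\}$. We require that they extend smoothly to $\tau=0$ on the complement of $\{F_0<1\}$. Extend $F_\tau$ from $\{F_0\le2\}$ to $X$ in the same way, keeping $F_0>2$ on the new region. Then \eqref{Fbounds} holds on $X$, with $\gamma_\tau$ in place of $\bar g_\tau$. The tensor
\[
S_\tau=\partial_\tau\gamma_\tau-2\Ric(\gamma_\tau)
\]
vanishes on $\{F_0\le2\}$ and is bounded together with its derivatives. The metrics $\tau^{-1}\gamma_\tau$ have uniformly bounded geometry.

For a symmetric tensor $k$ on $X$, let $\|k\|_{C^i}$ denote the norm of $\tau^{-1}k$ with respect to $\tau^{-1}\gamma_\tau$. Define a tensor on $Z$ by
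\[
k^\flat=\tau^{-1}(\Psi_\tau^{-1})^*\big((1-\chi(F_0))k\big).
\]
For a large constant $f_0$, fixed in the next lemma, define
\[
\psi_\tau=2-\min\big\{1,(f_0\tau/F_\tau)^{1/2}\big\}\in[1,2].
\]

\begin{lemma}\label{barrier}
There are constants $f_0$ and $C$ with the following property. Let $\tau$ be small, and let $G=\gamma_{\tau-t}+k$ solve
\begin{equation}\label{orbflow}
\partial_tG=-2\Ric(G)+\Lie_{D(G,\gamma_{\tau-t})}G
\end{equation}
for $t\in[0,\tau/2]$, with $|k|$ small. Suppose that $|k|^2\le A\psi_\tau$ at $t=0$, and that $|k|^2\le A$ on $\{F_{\tau-t}\le f_0(\tau-t)\}$ for all $t$. Then
\[
|k|^2\le(A+Ct)\psi_{\tau-t}.
\]
\end{lemma}

\begin{proof}
Write $\sigma=\tau-t$ and $F=F_\sigma$. By \eqref{deturck} we have $\partial_tk=\Delta_Lk+\mathcal N(k)+S_\sigma$. Since $|k|$ is small, \eqref{Fbounds} gives
\begin{equation}\label{ksq}
(\partial_t-G^{ab}\nabla_a\nabla_b)|k|^2\le C'F^{-1}|k|^2+C' .
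\end{equation}
On $\{F>f_0\sigma\}$, the bounds \eqref{Fbounds} also give
\[
\partial_t\psi_\sigma=\tfrac12f_0^{1/2}(\sigma F)^{-1/2}\big(1+O(\sigma/F)\big),\qquad|\nabla^2\psi_\sigma|\le Cf_0^{1/2}(\sigma F)^{-1/2}\,\frac\sigma F .
\]
If $f_0$ is large, then on this region
\[
(\partial_t-G^{ab}\nabla_a\nabla_b)\psi_\sigma\ge\tfrac14f_0^{1/2}(\sigma F)^{-1/2}\ge\frac{f_0}{4F}\ge\frac{C'}F\psi_\sigma .
\]
So $(A+C't)\psi_\sigma$ is a supersolution of \eqref{ksq} there, and the maximum principle applies.
\end{proof}

Fix $a=\min\{\lambda/2,1/25\}$, and note that $4a/5<\beta/4$. Let $\tau_0$ be small, and put $\delta=\tau_0^{a/4}$. From now on, constants do not depend on $\tau_0$.

\begin{definition}\label{admissible}
A smooth metric $g$ is \emph{admissible at scale $\tau\le\tau_0$} if there are a metric $G=\gamma_\tau+k$ on $X$ and sizes $\ell_p$ such that:
\begin{itemize}
\item[(A1)] $\tau^{-1}g$ is a $1$-desingularization of $\tau^{-1}G$ with sizes $\ell_p$, and $|\log(\ell_p/\tau^\beta)|\le1-\tau^{a/2}$;
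\item[(A2)] $|k|^2\le(2\tau_0^a-\tau^a)\psi_\tau$ and $\|k\|_{C^{20}}\le\delta$;
\item[(A3)] $\|k^\flat\|_f\le\tau^a$ and $\|\Pi k^\flat\|_f\le\delta\tau^a$.
\end{itemize}
\end{definition}

\begin{proposition}\label{induction}
If $\tau_0$ is small enough, the following holds. Let $g_0$ be admissible at scale $\tau$. Then its Ricci flow exists on $[0,\tau/2]$, and there is a $t_*\in[\frac14,\frac13]$ such that $g(t_*\tau)$ is admissible at a scale
\[
\tau''=(1-t_*)\tau\,\big(1+O(\tau^a)\big).
\]
In this step, $\log(\ell_p/\tau^\beta)$ changes by $O(\tau^{4a/5})$.
\end{proposition}

\begin{proof}
\emph{Step 1: the orbifold flow.} Solve \eqref{orbflow} with initial metric $G$. Since $F_\sigma\ge c\sigma$, inequality \eqref{ksq} shows that $|k|\le C\tau_0^{a/2}$ on $[0,\tau/2]$, as long as the solution exists. By Lemma \ref{interior} at scale $\sqrt\tau$, it exists on this whole interval, and
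\begin{equation}\label{kreg}
\|k\|_{C^{18}}\le C\delta\ \text{ for all }t,\qquad\|k\|_{C^i}\le C_i\tau_0^{a/2}\ \text{ for }t\ge\tau/5\text{ and all }i.
\end{equation}

Put $s=-\log(1-t/\tau)$, and let $u(s)=k^\flat$, computed at scale $\tau-t$. By \eqref{grs} and \eqref{deturck},
\[
\partial_su=L_fu+\mathcal R,\qquad\|\mathcal R\|_f\le C\delta\big(\|u\|_f+\|\nabla u\|_f\big)+C\tau .
\]
Here we used \eqref{kreg} to bound $\mathcal N(k)$ pointwise. The errors due to the cut-off are bounded and are supported where $f\ge c/\tau$, so their norm is at most $C\tau$. Pairing the equation with $u$ gives
\[
\sup_s\|u\|_f^2+\int\|\nabla u\|_f^2\,ds\le C\tau^{2a}.
\]
Hence $\int\|\mathcal R\|_f\,ds\le C\delta\tau^a$. By Duhamel's formula and (A3),
\begin{equation}\label{decay}
\|u(s)\|_f\le(e^{-\lambda s}+C\delta)\tau^a,\qquad\|\Pi u(s)\|_f\le C\delta\tau^a .
\end{equation}
We interpolate between this $L^2$-bound and the $C^{18}$-bound. This shows that, during the whole step,
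\begin{equation}\label{local}
\|u\|_{C^2(\{f\le f_0\})}\le C\tau^{4a/5}.
\end{equation}
In particular Lemma \ref{barrier} applies with $A=2\tau_0^a-\tau^a$, and
\begin{equation}\label{supk}
|k|^2\le(2\tau_0^a-\tau^a+C\tau)\psi_{\tau-t}.
\end{equation}

\emph{Step 2: the bubbles.} After pulling back by diffeomorphisms and rescaling by $\tau$, the metrics $G(t)$ form a Ricci flow on $[0,\frac12]$. By \eqref{kreg} it satisfies \eqref{bdd} with a fixed $C_0$. We apply Proposition \ref{step} with a small fixed $\alpha$. Here $\eps$ is comparable to $\tau^\beta$. We obtain a time $t_*$ and a tensor $j$.

By Lemma \ref{Zlemma} and \eqref{local}, the rescaled flow satisfies
\[
\kappa_p(t)=-\frac{\frac12+\beta}{1-t}+O(\tau^{4a/5}).
\]
Part (1) of Proposition \ref{step} therefore gives
\begin{equation}\label{sizes}
\log\frac{\ell_p(t)}{\ell_p}=\big(\tfrac12+\beta\big)\log(1-t)+O(\tau^{4a/5}).
\end{equation}

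Let $\tau'=(1-t_*)\tau$. Transfer $j$ back to the gauge and scale of \eqref{orbflow}, and set
\[
G'=G(t_*\tau)+j=\gamma_{\tau'}+k'.
\]
The bounds on $j$ are covariant with respect to $G(t_*\tau)$. By \eqref{kreg} they imply $\|j\|_{C^{22}}\le C\tau^{2\beta}$, which is much smaller than $\delta\tau^a$. So $k'$ satisfies \eqref{decay} with $e^{-s}=1-t_*$, and $\|k'\|_{C^{22}}\le C\tau_0^{a/2}$.

\emph{Step 3: correcting the scale and the gauge.} By Corollary \ref{gauge}, there is a pair $(c,Y)$ of size at most $C\delta\tau^a$ such that
\[
\Pi\big(k'^\flat+\Lie_Yg_Z-2c\,\Ric\big)=0 .
\]
Use $\Psi_{\tau'}$ to regard $Y$ as a vector field on $X$, and let $\exp Y$ be its time-one flow. Put
\[
\tau''=(1+c)\tau',\qquad G''=(\exp Y)^*G'=\gamma_{\tau''}+k'' .
\]
Then $\|k''-k'\|_{C^{20}}\le C\delta\tau^a$. We compute $k''^\flat$ at scale $\tau''$. Since $\partial_\tau\gamma_\tau=2\Ric$ on $\{F_0\le2\}$, Taylor expansion gives
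\begin{equation}\label{regauge}
\big\|k''^\flat-\big(k'^\flat+\Lie_Yg_Z-2c\,\Ric\big)\big\|_f\le C\delta^2\tau^a .
\end{equation}
Indeed, the remainder consists of a cut-off error $O(\tau)$, terms quadratic in $(c,Y)$, and terms bilinear in $(c,Y)$ and $k'$. The last kind includes the effect of replacing $\Psi_{\tau'}$ by $\Psi_{\tau''}$. Their coefficients grow at most polynomially, and $\|k'\|_{C^2}\le\delta$.

\emph{Step 4: admissibility.} We check Definition \ref{admissible} for $g(t_*\tau)$, with $G''$ and $\tau''$. Note that $\frac12\le\tau''/\tau\le\frac45$.

By \eqref{decay} and \eqref{regauge},
\[
\|k''^\flat\|_f\le\big((1-t_*)^\lambda+C\delta\big)\tau^a,\qquad\|\Pi k''^\flat\|_f\le C\delta^2\tau^a .
\]
Since $\lambda\ge2a$ and $1-t_*\le\frac34$, this gives (A3) when $\delta$ is small.

Next, $\|k''\|_{C^{20}}\le C\tau_0^{a/2}\le\delta$. Adding $j$ and making the correction of Step 3 changes $|k|^2$, and also the right side of \eqref{supk}, by at most $C\delta\tau^a$. This error and the term $C\tau$ in \eqref{supk} are much smaller than $\tau^a-(\tau'')^a$. So (A2) holds.

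Finally, $G''$ is isometric to $G'$. By part (3) of Proposition \ref{step}, $\tau^{-1}g(t_*\tau)$ is an $\alpha$-desingularization of $\tau^{-1}G''$. Rescaling by the bounded factor $\tau/\tau''$ makes it a $1$-desingularization, provided that $\alpha$ was chosen small. The new sizes are $\ell_p(t_*)(\tau/\tau'')^{1/2}$. By \eqref{sizes}, the quantity $\log(\ell_p/\tau^\beta)$ changes by $O(\tau^{4a/5})$. This is much smaller than $\tau^{a/2}-(\tau'')^{a/2}$, so (A1) holds.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\tau_0$ as in Proposition \ref{induction}. Let $\hat g$ be a gluing of $\tau_0^{-1}\gamma_{\tau_0}$ with $\eps=\tau_0^\beta$ and $w=0$. This is a metric on $M$. Let $\mathcal O$ be the set of smooth metrics $\tau_0(\hat g+h)$ for which $h$ satisfies the inequalities of Definition \ref{desing} with $\alpha=1$. This set is non-empty and open in the $C^4$-topology. Its elements are admissible at scale $\tau_0$, with $k=0$.

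Let $g(t)$ be the Ricci flow starting at an element of $\mathcal O$. Iterating Proposition \ref{induction} gives times $t_n$ and scales $\tau_n$ such that $g(t_n)$ is admissible at scale $\tau_n$. The scales decrease geometrically, and
\[
t_{n+1}-t_n=\tau_n-\tau_{n+1}+O(\tau_n^{1+a}).
\]
So $t_n$ increases to a finite time $T$, the flow exists on $[0,T)$, and $T-t_n=\tau_n(1+O(\tau_n^a))$.

Since $t_*\le\frac13$, we have $t_*+\frac15(1-t_*)\le\frac7{15}<\frac12$. Hence the intervals $[t_n+\frac15\tau_n,\,t_n+\frac12\tau_n]$ cover all times close to $T$. On the $n$-th interval, part (2) of Proposition \ref{step} describes $\tau_n^{-1}g(t)$. Up to isometry it is $\hat g+h$, where $\hat g$ is a gluing of the orbifold flow of the $n$-th step. By \eqref{kreg} and \eqref{decay}, these orbifold metrics, rescaled by $(T-t)^{-1}$, converge to $g_Z$ smoothly on compact sets. The sizes of the bubbles tend to zero. The tensor $h$ tends to zero uniformly, and smoothly away from the singular points. This gives the convergence in (1) for any base points in the bubbles.

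At the scale of a bubble, $h$ tends to zero smoothly and $\hat g$ converges to $b$. This gives the bubbling in (2). Moreover,
\[
|\Rm(\hat g+h)|=|\Rm(\hat g)|+O(\eps^{-7/5})
\]
everywhere. By Lemma \ref{errors}, the maximum of the curvature is therefore attained at distance $O(\eps)$ from one of the two bubbles. This completes the proof of (1) and (2).

The errors $O(\tau_n^{4a/5})$ in Proposition \ref{induction} are summable. Together with \eqref{sizes}, this shows that the unrescaled size of the bubble at $p$ is asymptotic to $c_p(T-t)^{1/2+\beta}$ for some $c_p>0$. Hence
\[
(T-t)^{1+2\beta}\max_M|\Rm_{g(t)}|\longrightarrow\frac{\max_V|\Rm_b|}{\min_pc_p^2},
\]
and $1+2\beta=2-1/\sqrt2$. In particular $T$ is the first singular time. Finally, $|k|$ and $|h|$ stay small, so the volume of $g(t)$ is at least half the volume of $\{F_0\ge1\}$ with respect to $\gamma_0$. This proves (3). \qed

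\subsection{Proof of Corollary \ref{cor}}

Orient $N$ by the complex structure of $Z$. Its boundary is the link of $\C^2/\la\mathrm{diag}(\xi,\xi^{-1})\ra$. With the opposite orientation this is the link of $\C^2/\la\mathrm{diag}(\xi,\xi)\ra$, which bounds the disc bundle over $S^2$ of Euler number $-9$. Let $M_0$ be the union of $N$ and this disc bundle.

The fundamental group of the regular part of $Z$ is $\Z_9$, and it is generated by loops in $\partial N$. The fundamental group of $V$ is generated by loops in its end. So $\pi_1(\partial N)\to\pi_1(N)$ is onto, and $M_0$ is simply connected.

Both $V$ and the lens spaces have trivial second rational homology. Hence $H_2(M_0;\mathbb Q)$ has a basis consisting of the image of $E$ and the zero section of the disc bundle. These two classes are orthogonal and have negative squares. A definite unimodular form of rank two is diagonal. By Freedman's theorem \cite{Fre}, $M_0$ is homeomorphic to $\mathbb{CP}^2\#\mathbb{CP}^2$ after reversing its orientation. A connected sum with $Y$ can be formed inside the disc bundle, so $M_0\#Y$ contains $N$. The corollary now follows from Theorem \ref{main}. \qed

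\begin{remark}
The order nine is forced in this construction. For odd $m\ge3$, the quotient of FIK by $\Z_m\subset SU(2)$ has two singular points, of type $\frac1m(1,2)$ in the reversed orientation. The Ricci-flat K\"ahler ALE manifolds with $b_2=0$ and non-trivial group have groups $\frac1{n^2}(1,nl-1)$ with $l$ prime to $n$ \cite{Suv,Wri}. These agree only for $n=3$. We do not know whether $Z$ is the only orbifold shrinker which is stable in the sense of Theorem \ref{main}. We also do not address the continuation of the flow past the time $T$.
\end{remark}

\end{document}
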